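\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{THEOREM}
\newtheorem{lem}{LEMMA}
\newtheorem{cor}{COROLLARY}
\newtheorem{prop}{PROPOSITION}
\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\up{\uparrow}
\newcommand\dn{\downarrow}
\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\newcommand\om{\omega}
\newcommand\ls{\lesssim}
\newcommand\op{{\rm op}}
\newcommand\cE{{\cal E}}
\newcommand\cT{{\cal T}}
\newcommand\cK{{\cal K}}
\newcommand\cP{{\cal P}}
\newcommand\cW{{\cal W}}
\newcommand\re{{\rm Re}\,}
\newcommand\1{{\bf 1}}
\renewcommand\rho\varrho

\begin{document}
\title{\bf Ground state energy of the low density Hubbard model\\ to third order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the ground state energy per site of the repulsive Hubbard model on $\Z^3$ through third order in the scattering length $a$, with an error $O(a^4\rho^3)$. The upper and lower bounds hold whenever $a^3\rho$ is small, uniformly in the coupling constant $0\le g\le\infty$. In particular, we obtain the Huang--Yang formula for the lattice gas, together with the term of order $\rho^{8/3}$ that follows it.
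\end{abstract}

\section{Introduction}

The ground state energy density of a dilute gas of repulsive spin $1/2$ fermions in $\R^3$, with spin densities $\rho_\up,\rho_\dn$, total density $\rho$ and scattering length $a$, has the expansion
\begin{equation}\label{HY}
\tfrac35(6\pi^2)^{2/3}\big(\rho_\up^{5/3}+\rho_\dn^{5/3}\big)+8\pi a\rho_\up\rho_\dn+a^2\rho_\up^{7/3}F_{\rm HY}(\rho_\dn/\rho_\up)+o(\rho^{7/3}),
\end{equation}
with an explicit function $F_{\rm HY}$. The first two terms were established by Lieb, Seiringer and Solovej \cite{LSS}; see \cite{FGHP,Gia} for other proofs and better error bounds. The third was predicted by Huang and Yang \cite{HY}. It was proved by Giacomelli, Hainzl, Nam and Seiringer \cite{GHNS1,GHNS2} for square-integrable potentials and comparable spin densities, with an error $O(\rho^{7/3+1/120})$. Related results at positive temperature and in two dimensions are in \cite{CWZ,HSS}. The next term, of order $\rho^{8/3}$, is known from formal perturbation theory \cite{DM,Ef,WDS}, but to our knowledge it has not been derived rigorously for a gas with both spin components present.

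For the Hubbard model, the analogue of the first two terms of \eqref{HY} is due to Giuliani \cite{G} (upper bound) and to Seiringer and Yin \cite{SY} (lower bound). The latter authors obtain the term $8\pi a\rho_\up\rho_\dn$ with a relative error $(a\rho^{1/3})^{1/15}$. We know of no later improvement.

In this paper we compute the next two orders for the Hubbard model, with matching upper and lower bounds and including infinite repulsion. The relative error in the interaction energy becomes $(a\rho^{1/3})^3$ at comparable spin densities.

\subsection{Model and Main Result}

Let $E_0(N_\up,N_\dn,L)$ be the ground state energy of
\[
H=-\sum_{i=1}^{N_\up}\Delta_{x_i}-\sum_{j=1}^{N_\dn}\Delta_{y_j}+g\sum_{i,j}\delta_{x_i,y_j},\qquad 0\le g\le\infty ,
\]
on functions that are antisymmetric in the $x_i$ and in the $y_j$. The particles move in a cube of side $L$ in $\Z^3$, with Dirichlet or periodic boundary conditions. Limits $L\to\infty$ are taken with $N_\sigma/L^3\to\rho_\sigma\in[0,1]$, and $\rho=\rho_\up+\rho_\dn$. We write $dp$ for Lebesgue measure divided by $(2\pi)^3$, and $E(p)=2\sum_j(1-\cos p^j)$ on the torus $[-\pi,\pi]^3$. The scattering length is given by
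\[
\frac1{8\pi a}=\frac1g+\gamma,\qquad \gamma=\int\frac{dp}{2E(p)} .
\]

Let ${\cal F}_\sigma=\{E\le\mu_\sigma\}$ be the Fermi sea of measure $\rho_\sigma$, and $e_0=\sum_\sigma\int_{{\cal F}_\sigma}E\,dp$. There are four kinds of excitations: \emph{particles} with momenta in $M_1={\cal F}_\up^c$ and $M_2={\cal F}_\dn^c$, and \emph{holes} with momenta in $M_3=-{\cal F}_\up$ and $M_4=-{\cal F}_\dn$. Their energies are $\om_i=|E-\mu_\sigma|$, with $\sigma$ the corresponding spin. For $\{i,j,l,m\}=\{1,2,3,4\}$ define, on $M_l\times M_m$,
\[
\Pi_{ij}(p_l,p_m)=\int_{M_i}\frac{\1_{M_j}(p_j)\,dp_i}{\om_1(p_1)+\om_2(p_2)+\om_3(p_3)+\om_4(p_4)},\qquad p_j=-p_i-p_l-p_m ,
\]
and set
\begin{align}
e_2&=\int_{M_3\times M_4}(\gamma-\Pi_{12}),\label{e2}\\
e_3&=\int_{M_3\times M_4}(\gamma-\Pi_{12})^2+\int_{M_1\times M_2}\Pi_{34}^2-\int_{M_2\times M_3}\Pi_{14}^2-\int_{M_1\times M_4}\Pi_{23}^2 .\label{e3}
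\end{align}
These coefficients do not depend on $g$. We shall see that $|e_2|\le C\rho^{1/3}\rho_\up\rho_\dn$ and $|e_3|\le C\rho^{8/3}$.

\begin{thm}\label{thm1}
There are universal constants $c,C>0$ such that, for all $0\le g\le\infty$ and all densities with $a^3\rho\le c$,
\[
\limsup_{L\to\infty}\Big|\frac{E_0(N_\up,N_\dn,L)}{L^3}-e_0-8\pi a\rho_\up\rho_\dn-(8\pi a)^2e_2-(8\pi a)^3e_3\Big|\le Ca^4\rho^3 .
\]
\end{thm}

The theorem covers low density at any coupling, and weak coupling at any density. To compare it with \eqref{HY}, let $e_2^{\rm cont}$ and $e_3^{\rm cont}$ be given by \eqref{e2} and \eqref{e3} with the torus replaced by $\R^3$ and $E(p)$ by $p^2$. Here $\gamma-\Pi_{12}$ is read as a single, convergent integral over $p=(p_1-p_2)/2$. Then $(8\pi)^2e_2^{\rm cont}=\rho_\up^{7/3}F_{\rm HY}(\rho_\dn/\rho_\up)$ is the Huang--Yang term \cite{GHNS1}, and $e_3^{\rm cont}$ is homogeneous of degree $8/3$ in the densities. Put
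\[
\beta=\int_0^\infty s\Big[\int e^{-2sE(p)}dp-(8\pi s)^{-3/2}\Big]ds .
\]

\begin{cor}\label{cor1}
Under the same assumptions, the energy per site equals
\begin{multline*}
e_0+8\pi a\rho_\up\rho_\dn+a^2\rho_\up^{7/3}F_{\rm HY}(\rho_\dn/\rho_\up)+(8\pi a)^3e_3^{\rm cont}\\
-(8\pi a)^2\,\frac{12\beta+\gamma}{40}\,(6\pi^2)^{2/3}\rho_\up\rho_\dn\big(\rho_\up^{2/3}+\rho_\dn^{2/3}\big)+O(a^2\rho^3).
\end{multline*}
\end{cor}

Thus the Huang--Yang formula holds with error $O(a^2\rho^{8/3})$, and the coefficient of this error is identified. The second line is the effective range correction of the lattice, of the kind discussed in \cite{WC}; numerically $\gamma\approx0.126$ and $\beta\approx0.003$. The remainder in Theorem~\ref{thm1} has the size of the fourth-order term of perturbation theory \cite{WDS}, which we do not compute.

That remainder involves the total density. The following complement improves the bound of \cite{SY} also when one spin component is much rarer than the other.

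\begin{thm}\label{thm2}
For all $g$, $\rho_\up$ and $\rho_\dn$, with a universal constant $C$,
\[
\liminf_{L\to\infty}L^{-3}E_0(N_\up,N_\dn,L)\ge e_0+8\pi a\rho_\up\rho_\dn\big(1-Ca\rho^{1/3}\big).
\]
\end{thm}

The proof starts from two ideas of Giacomelli, Hainzl, Nam and Seiringer. One is to write energy denominators as integrals over an imaginary time \cite{GHNS1}. The other is to complete one square in the kinetic energy and one in the interaction \cite{GHNS2}. Squares of this type also appear in \cite{CHN}, and in Hastings' work on sums of squares and perturbation theory in finite systems \cite{Ha}. The particle-hole formulation of the dilute gas comes from \cite{FGHP}.

We add three ingredients. First, we complete the squares a second time, and show that in \emph{every} translation invariant state the remaining terms equal the third-order energy, up to a fraction of the squares and the allowed error. Second, the upper bound then requires only a state in which the kinetic square is small. We take a coupled cluster state \cite{CK}, whose norm never has to be computed, so neither localization nor a cluster expansion is needed. Third, large $g$ is reached through a differential inequality along a family of auxiliary Hamiltonians.

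Section~\ref{s2} fixes the notation, and Section~\ref{s3} contains four lemmas. Theorem~\ref{thm1} is proved in Section~\ref{s4}, and the other two statements in Section~\ref{s5}.

\section{Preliminaries}\label{s2}

\subsection{Notation}

The two boundary conditions differ by $O(L^2)$ bounded terms, so we work on a torus. We assume $\rho>0$ and, until Section~\ref{limits}, $0<g<\infty$.

We rescale lengths by $k=\rho^{1/3}$. Thus $x\in k(\Z/L\Z)^3$ and $\int dx=k^3\sum_x$, while $\int dp=(kL)^{-3}\sum_p$ runs over the dual lattice. The delta function is $\delta(x)=k^{-3}\delta_{x,0}$, and $|x|$ is the distance to $0$ on the torus. With fermion fields obeying $\{c_\sigma(x),c_\sigma^*(y)\}=\delta(x-y)$,
\[
k^{-2}H=\sum_\sigma\int c_\sigma^*E_kc_\sigma\,dx+\tilde g\int b^*b\,dx,\qquad E_k(p)=k^{-2}E(kp),\quad \tilde g=gk,\quad b=c_\dn c_\up .
\]
The rescaled densities are $\nu_\sigma=N_\sigma/(kL)^3$. We write $\ls$ for an inequality up to a universal constant. Throughout, $L$ is large, depending on the densities and on the parameter $\eps$ below, but not on $g$.

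A \emph{state} $\langle\cdot\rangle$ is a translation invariant density matrix with particle numbers $N_\up,N_\dn$. Its rescaled energy is $\cE=\langle H\rangle/(k^5L^3)$. For operators $F,F'$ put
\[
(F,F')=\langle F^*F'\rangle,\qquad \|F\|=(F,F)^{1/2}.
\]
The operator norm is $\|F\|_\op$, so that $\|FF'\|\le\|F\|_\op\|F'\|$. For operators, $F=F'+O(t)$ means $\|F-F'\|\ls t$.

A \emph{field} is the family $F(x)$ of translates of one operator. When the point is omitted, all fields in an expression are taken at the same point. Fourier multipliers $f(p)$ act on fields by convolution. Since translations are unitary for $(\cdot,\cdot)$,
\begin{equation}\label{mult}
|f|\le f'\quad\Longrightarrow\quad\|fF\|\le\|f'F\| .
\end{equation}

\subsection{Scattering Length}

Set
\[
\la=8\pi ak,\qquad\Gamma=\gamma/k,\qquad\text{so that}\qquad 1/\la=1/\tilde g+\Gamma,\qquad \la\ls k\ls1 .
\]
We assume that $\la$ is small, and write $\ell=\log(1/\la)$ and $\bar s=s+k^2$.

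Let $K_s\ge0$ be the kernel of $e^{-sE_k}$. It is even, and for $0\le s\le2$
\begin{equation}\label{heat}
\|K_s\|_1=1,\quad\|K_s\|_\infty\ls\bar s^{-3/2},\quad\int|x|^2K_s\le6s,\quad\|\partial_sK_s\|_1\ls\frac1{\bar s},\quad\int_0^1\|K_s\|_2^2\,ds=\Gamma+O(1).
\end{equation}
For the fourth bound, note that on $\Z$ one has $\Delta e^{s\Delta}=-(\nabla e^{s\nabla})(\nabla^*e^{s\nabla^*})$. The kernel of $e^{s\nabla}$ is a Poisson distribution, so each factor has $\ell^1$ norm at most $\min(2,s^{-1/2})$. The last relation follows from $\int_0^\infty e^{-2sE_k}ds=1/(2E_k)$ as $L\to\infty$.

\subsection{Non-interacting Fermions}

In finite volume, let ${\cal F}_\sigma$ consist of $N_\sigma$ momenta of lowest energy $E_k$, and let $\mu_\sigma\ls1$ be the largest of these energies. Let $\Omega$ be the corresponding Slater determinant and $\cE_0$ its rescaled kinetic energy. Define $M_i$ as before. We give the excitations a small gap, $\om_i=|E_k-\mu_\sigma|+\eps$ with $0<\eps\le\la^4$. All bounds are uniform in $\eps$.

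Write $c_\up=a_1+a_3^*$ and $c_\dn=a_2+a_4^*$, where $a_i$ has momenta in $M_i$ and $a_i\Omega=0$. Then
\[
b=D+m+h,\qquad D=a_2a_1,\quad m=a_4^*a_1-a_3^*a_2,\quad h=a_4^*a_3^* .
\]
In every state $\|a_1\|=\|a_3\|$ and $\|a_2\|=\|a_4\|$. With $n^2=\|a_3\|^2+\|a_4\|^2\ls1$,
\begin{equation}\label{en}
\cE=\cE_0+\sum_i\|\om_i^{1/2}a_i\|^2-2\eps n^2+\tilde g\|b\|^2 .
\end{equation}
Conservation of momentum implies that $\langle a_3(x)a_1(y)\rangle=\langle a_4(x)a_2(y)\rangle=0$.

For a field $F$ with momenta in $M_i$, put $F(s)=e^{-s\om_i}F$. A dot denotes $-\partial_s$. For an index set $J$, let $a_J(x,s)=\prod_{j\in J}a_j(x,s)$; likewise $D(s)$ and $h(s)$ are products of factors at time $s$. Let $G_i(x,s)$ be the kernel of $\1_{M_i}e^{-s\om_i}$, and $G_J=\prod_{j\in J}G_j$. Normal ordering gives
\begin{equation}\label{wick}
a_J(x,s)\,a_J(y,s')^*=\sum_{I\subset J}(-1)^{|I|}G_{J\setminus I}(x-y,s+s')\,a_I(y,s')^*a_I(x,s).
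\end{equation}

Since $E$ is a Morse function in three dimensions, its density of states at energy $t$ is $O(\sqrt t)$. Hence $\int_{\om_i\le\theta}dp\ls\theta+\theta^{3/2}$ for all $\theta>0$; the gap makes this true in finite volume. Also $p^2\ls1+\om_i\ls k^{-2}$, and $\om_i\ls1$ for holes. Define
\[
v(s)=(1+s)^{-1/2},\qquad u(s)=\bar s^{-3/4}+v(s),\qquad u_1=u_2=u,\quad u_3=u_4=v .
\]
Then
\begin{equation}\label{G1}
\|a_i(x,s)\|_\op=\|G_i(s)\|_2\ls u_i(s),\qquad\|G_i(s)\|_\infty\ls u_i(s)^2 .
\end{equation}
We split $G_i=G_i'+G_i''$, where $G_i'=\1_{s\le2}\,e^{s(\mu_\sigma-\eps)}K_s$ for particles and $G_i'=0$ for holes. For $s\le2$ the multiplier of $G_i''$ is bounded and has bounded support. With derivatives taken away from $s=2$,
\begin{equation}\label{G2}
\|G_i'\|_1+\bar s\|\dot G_i'\|_1\ls\1_{s\le2},\qquad\|G_i''\|_2\ls v,\quad\|G_i''\|_\infty\ls v^2,\quad\|\dot G_i''\|_2\ls v^3 .
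\end{equation}
It follows that
\begin{equation}\label{G3}
\|G_iG_j\|_1\ls v^2\ \text{ unless $i,j\le2$ and $s<1$},\qquad\|G_1G_2-K_s^2\|_1\ls s^{-1/2}\ \text{ for }s\le1 .
\end{equation}
The second bound also holds for $G_1'G_2'$. Combined with \eqref{heat}, it yields
\begin{equation}\label{scal}
\int_0^1ds\int dx\,(G_1G_2)(x,s)\,e^{iP\cdot x-sw}=\Gamma+O(1)\qquad\text{for }|P|,|w|\ls1 .
\end{equation}

Let $\cE_2$ and $\cE_3$ be the rescaled finite-volume versions of \eqref{e2} and \eqref{e3}, with $\Gamma$ in place of $\gamma$. In particular,
\begin{equation}\label{E2}
\cE_2=\Gamma\nu_\up\nu_\dn-\int_0^\infty ds\int dx\,G_1G_2G_3G_4 .
\end{equation}
Using \eqref{scal} for $s\le1$, and \eqref{G1}, \eqref{G3} for $s\ge1$, we get $|\cE_2|\ls\min\nu_\sigma$. Our goal is to show that $\min\cE=\cE_*+O(\la^4)$, where
\[
\cE_*=\cE_0+\la\nu_\up\nu_\dn+\la^2\cE_2+\la^3\cE_3 .
\]

\section{Auxiliary Lemmas}\label{s3}

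The following polynomials contain only creation operators:
\begin{align*}
S&=-\la\int_0^\infty ds\int dy\,D(y,s)^*h(y,s),\\
T_i&=-[a_i,S]=\pm\la\int_0^\infty G_i(s)*a_{\{i\}^c}(s)^*\,ds,\\
B_{ji}(\tau)&=-\{a_j(\tau),T_i(\tau)\}=\pm\la\int_0^\infty(G_iG_j)(s+\tau)*a_{\{i,j\}^c}(s)^*\,ds\qquad(i\ne j).
\end{align*}
We write $B_{ji}=B_{ji}(0)$. In particular $B_{21}=-\la\int_0^\infty(G_1G_2)(s)*h(s)\,ds$. Put
\[
A_i=a_i+T_i,\qquad\eta=B_{21}+\la\Gamma h,\qquad Y=m+\eta .
\]
The vectors $\eta\Omega$ and $B_{ji}\Omega$ have the momentum kernels $\la(\Gamma-\Pi_{12})$ and $\pm\la\Pi_{ij}$. Hence, with the subscript $0$ referring to the state $\Omega$,
\begin{equation}\label{E3}
\la^2\cE_3=\|\eta\|_0^2+\|B_{43}\|_0^2-\|B_{41}\|_0^2-\|B_{32}\|_0^2 .
\end{equation}
We also need the seminorms
\[
\|F\|_{(s)}=\|F\|+\max_{j\le2}\sup_y\|a_j(y,s)F\|,\qquad\|F\|_+=\sup_{s\ge0}\|F\|_{(s)} .
\]

\subsection{Lemma One}

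The first lemma bounds polynomials in the creation operators.

\begin{lem}\label{L1}
(a) Let $C(y)$ be polynomials in $a_2^*,a_3^*,a_4^*$ of a fixed parity, with $\|C(y)\|_\op\le c$. Then
\[
\Big\|\int\phi(y)\,a_1^*(y,s)\,C(y)\,dy\;F\Big\|\ls c\,(\|\phi\|_1+\|\phi\|_2)\|F\|_+ .
\]
The same holds with the indices $1$ and $2$ exchanged.

(b) If $|J|=3$, then
\[
\Big\|\int\phi(y)\,a_J(y,s)^*dy\;F\Big\|\ls\|\phi\|_2\,u(s)v(s)\|F\|_+ .
\]
If $J\supset\{3,4\}$, the operator norm is bounded by $C\|\phi\|_2\,uv$. For $s\le1$ the hole factors may also be taken at time $0$.

(c) We have $\|T_i\|\ls\la$ and $\|\dot T_i(\tau)F\|\ls\la u_i(\tau)v(\tau)^{3/2}\|F\|_+$. For $i\le2$, moreover, $\|T_i\|_\op\ls\la$ and $\|\dot T_i(\tau)\|_\op\ls\la u(\tau)v(\tau)^{3/2}$.

(d) There is a representation $\eta=\int(f_ta_4)^*(f_t'a_3)^*dt$ with multipliers on $M_4$ and $M_3$ such that
\[
\int\big(\|f_t\|_\infty\|f_t'\|_2+\|f_t\|_2\|f_t'\|_\infty\big)dt\ls\la .
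\]
In particular $\|\eta\|_\op\ls\la$ and $\|Y\|\ls n+\la$.
\end{lem}

\begin{proof}
(a) Square the left side and normal order $a_1a_1^*$. The multiplier of $G_1$ is at most $1$, so the contraction is at most $c^2\|\phi\|_2^2\|F\|^2$. In the other term, $a_1$ commutes or anticommutes with $C$. This term is therefore at most $c^2\|\phi\|_1^2\|F\|_+^2$.

(b) Square and apply \eqref{wick}. The kernels $G_{J\setminus I}$ are positive definite, so the terms with $|I|$ odd are nonpositive. The term $I=\emptyset$ is at most $\|\phi\|_2^2\|F\|^2$ times the supremum of the multiplier of $G_J(2s)$. This supremum is bounded by the product of any two of the three numbers $G_j(0,2s)$, and hence by $Cu^2v^2$. A term with $|I|=2$ is at most $\|\phi\|_2^2\sup_y\|a_I(y,s)F\|^2$. If $I$ contains a hole, then $\|a_I\|_\op\ls uv$. Otherwise $\|a_IF\|\ls\min(u,u^2)\|F\|_+\ls uv\|F\|_+$. None of these estimates uses translation invariance of the state, so the operator bound follows too.

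(c) Apply (b) to the part $G_i''$, and the triangle inequality to the part $G_i'$. By \eqref{G2}, the bounds on $T_i$ reduce to $\int uv^2<\infty$. Those on $\dot T_i$ reduce to
\begin{equation}\label{int}
\int_0^\infty\frac{\1_{s+\tau\le2}}{\bar s+\tau}\,u(s)\,ds\ls\1_{\tau\le2}\,u(\tau),\qquad\int_0^\infty v(s+\tau)^3u(s)v(s)\,ds\ls v(\tau)^{5/2}.
\end{equation}

(d) Each translate of $h(s)$ is a product of the stated form, with cost $O(v(s))$. By \eqref{G3} and \eqref{heat}, we may thus replace $G_1G_2$ by $\1_{s\le1}K_s^2$, and $\Gamma$ by $\int_0^1\|K_s\|_2^2ds$. What remains has the momentum kernel
\[
\la\int_0^1ds\int dy\,K_s(y)^2\Big[1-\cos\big((p_3+p_4)\cdot y\big)\,e^{-s\om_3(p_3)-s\om_4(p_4)}\Big].
\]
By the addition formula for the cosine, the bracket is a sum of boundedly many products $f(p_4)f'(p_3)$ with $\|f\|_\infty\|f'\|_\infty\ls|y|^2+s$. Finally, $\int K_s^2(|y|^2+s)\,dy\ls s^{-1/2}$.
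\end{proof}

\subsection{Lemma Two}

For a field $F$ define
\[
\cT_1[F]=\int_0^1G_1(s)*\big(a_2^*(s)F\big)ds,\qquad\cT_2[F]=-\int_0^1G_2(s)*\big(a_1^*(s)F\big)ds,\qquad\cT_3=\cT_4=0 .
\]
By \eqref{mult} and \eqref{G1},
\begin{equation}\label{Tb}
\|\cT_i[F]\|\ls\|F\|,\qquad\|\om_i^{1/2}\cT_i[F]\|\ls k^{-1/2}\|F\|,\qquad\|\dot\cT_i[F](\tau)\|\ls\bar\tau^{-3/4}\|F\| .
\end{equation}
The next lemma evaluates the terms that are produced by completing the kinetic square.

\begin{lem}\label{L2}
(a) $W:=\sum_i\|\om_i^{1/2}T_i\|^2=\la^2\big(\Gamma\|h\|^2-\cE_2+O(n^2)\big)$.

(b) For every field $F$,
\[
\sum_i\|\om_i^{1/2}\cT_i[F]\|^2=\Gamma\|F\|^2-\frac12\int_0^1\!ds\!\int\! dy\,K_s(y)^2\|F(y)-F(0)\|^2+O\Big(\int_0^1\|F\|_{(s)}^2ds\Big).
\]

(c) For $0\le\tau\le1$ and $\cT_i=\cT_i[F]$,
\[
a_2(y,\tau)\dot\cT_1(x,\tau)-a_1(x,\tau)\dot\cT_2(y,\tau)=\int K_\tau(x-z)K_\tau(y-z)F(z)\,dz+O\big(u(\tau)\|F\|_{(\tau)}\big).
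\]
Moreover, $\|a_l(z,\tau)a_j(y,\tau)\dot\cT_i(x,\tau)\|\ls u(\tau)^2\|F\|_{(\tau)}$ for $i,j,l\le2$.
\end{lem}

\begin{proof}
(a) By \eqref{wick} and the product rule, $W=\la^2\sum_{I\subsetneq\{1,2,3,4\}}(-1)^{|I|}W_I$, where
\[
W_I=\int_0^\infty\!\!\int_0^\infty ds\,ds'\int dx\,\dot G_{I^c}(x,s+s')\,\langle a_I(0,s')^*a_I(x,s)\rangle .
\]
By \eqref{E2}, $W_\emptyset=\Gamma\nu_\up\nu_\dn-\cE_2$. For $I\ne\emptyset$, the $x$-integral is at most $\|a_I(s)\|\,\|a_I(s')\|$ times the supremum of the multiplier of $\dot G_{I^c}(t)$, where $t=s+s'$. This supremum is $\ls t^{-1}\prod_{j\in I^c}u_j(t)^2$, where any one factor of the product may be omitted. If $I^c$ contains only holes, $t^{-1}$ may be replaced by $v(t)^2$. Similarly $\|a_I(s)\|\ls n\prod_{j\in I}u_j(s)$, with any one factor omitted. We use $v(t)^2\le v(s)v(s')$ and distinguish three cases.

If $I\supset\{1,2\}$, the integrand is $\ls n^2(uv^2)(s)\,(uv^2)(s')$, so $W_I=O(n^2)$.

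If $I$ contains exactly one particle index, we omit both particle factors. The integrand is then $\ls n^2v(s)^2v(s')^2/(s+s')$. By Hilbert's inequality, $W_I=O(n^2)$.

If $I\subset\{3,4\}$, the last bound still holds for $t\ge1$. For $t\le1$ the multiplier is $O(t^{-5/2})$, and $\|a_I(s)-a_I(0)\|\ls sn$. So both times in the expectation can be set to $0$ at a cost $O(n^2)$. The time integral is then $\int_0^1t\dot G_{I^c}dt=\int_0^1G_{I^c}dt-G_{I^c}(1)$, and the last term contributes $O(n^2)$. The function $\langle a_I(0)^*a_I(x)\rangle\,G_{\{3,4\}\setminus I}(x,t)$ is a positive superposition of the exponentials in \eqref{scal}. Therefore
\[
W_I=\Gamma\,G_{\{3,4\}\setminus I}(0,0)\|a_I\|^2+O(n^2).
\]
By \eqref{wick}, these three terms add up, with their signs, to $\Gamma(\|h\|^2-\nu_\up\nu_\dn)+O(n^2)$.

(b) On $M_i$ the multipliers of $G_i$ and $G_i'$ agree, and off $M_i$ the function $E_k-\mu_\sigma+\eps$ is bounded. Hence, up to $O(\|F\|^2)$,
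\[
\|\om_1^{1/2}\cT_1\|^2=\int_0^1\!\!\int_0^1ds\,ds'\int dx\,\dot G_1'(x,s+s')\,\langle F(x)^*a_2(x,s)a_2^*(0,s')F(0)\rangle .
\]
Normal order $a_2a_2^*$. By \eqref{G2}, the normal ordered term and the term with $G_2''$ are bounded by $C\iint\|F\|_{(s)}\|F\|_{(s')}(s+s')^{-1}$, to which Hilbert's inequality applies. Adding the term $i=2$, we are left with $\langle F(x)^*F(0)\rangle$ integrated against
\[
\int_0^1\!\!\int_0^1(\dot G_1'G_2'+G_1'\dot G_2')(s+s')\,ds\,ds'=\int_0^1\big[(G_1'G_2')(s)-(G_1'G_2')(s+1)\big]ds .
\]
This differs from $\int_0^1K_s^2ds$ by $O(1)$ in $L^1$. Since $K_s$ is even, the claim follows from \eqref{heat}.

(c) The part of $\dot\cT_i(\tau)$ containing $\dot G_i''$ is $O(\|F\|)$, by \eqref{mult}. In the other part, move $a_j(y,\tau)$ past the creation operator. The normal ordered term, and the contraction with $G_j''$, are $O(u(\tau)\|F\|_{(\tau)})$ by \eqref{int}. Up to such an error, $a_j\dot\cT_i$ thus vanishes if $i=j$, and otherwise equals
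\[
\pm\int_0^1ds\int dz\,\dot G_i'(x-z,s+\tau)\,G_j'(y-z,s+\tau)\,F(z).
\]
The kernel has $L^1$ norm $O(u(\tau)^2)$, which gives the second claim. In the first claim, the two kernels add up to a total derivative in $s$. Its integral differs from $K_\tau(x-z)K_\tau(y-z)$ by $O(\bar\tau^{-1/2})$ in $L^1$.
\end{proof}

\subsection{Lemma Three}

The kinetic square that we shall keep is
\[
q^2=\sum_i\|\om_i^{1/2}A_i'\|^2,\qquad A_i'=A_i+\la\cT_i[Y].
\]
Put $\zeta=\la+n+q$ and $\xi=q+\la^2$. To bound $n$, we split the hole momenta at $\om_i=\theta$, as in \cite{GS,LSS}. By Lemma~\ref{L1}(c), $n\ls\theta^{1/2}+q\theta^{-1/2}+\la$. Optimizing over $\theta$ gives
\begin{equation}\label{n}
n\ls\la+q^{1/2},\qquad\la\zeta\ls\xi .
\end{equation}
From \eqref{mult} and \eqref{Tb},
\begin{equation}\label{A}
\|\dot A_i(\tau)\|\ls\xi u_i(\tau),\qquad\|\dot A_i(\tau)\|\ls q\bar\tau^{-1/2}+\la\zeta\bar\tau^{-3/4}.
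\end{equation}

We now show that $a_ja_i$ acts approximately like $B_{ji}$. Let $\alpha(\tau)$ and $\alpha'(\tau)$ be two annihilation operators evolving in time as above. Write $T_\alpha=-[\alpha,S]$ and $A_\alpha=\alpha+T_\alpha$. The anticommutation relations give
\begin{equation}\label{pair}
-\partial_\tau\big(\alpha'\alpha+\{\alpha',T_\alpha\}\big)=\alpha'\dot A_\alpha-\alpha\dot A_{\alpha'}+\dot T_\alpha\alpha'-\dot T_{\alpha'}\alpha .
\end{equation}
For $i\ne j$ let $R_{ji}(\tau)=a_j(\tau)a_i(\tau)-B_{ji}(\tau)$.

\begin{lem}\label{L3}
(a) $\|\dot R_{ji}(\tau)\|\ls\xi u_i(\tau)u_j(\tau)$ and $\|R_{ji}(1)\|\ls\ell\xi$.

(b) Let $\alpha=a_l(y,s)$ with $l\le2$, or $\alpha=(fa_l)(y)$ with $l\ge3$ and $|f|\le1$. Then $\|\alpha R_{ji}(1)\|\ls\xi$.
\end{lem}

Part (b) is what keeps the logarithm $\ell$ out of the final error.

\begin{proof}
We begin with bounds on $B_{ji}(\tau)$, assuming that $\tau\ge1$ or that $\{i,j\}\ne\{1,2\}$. By \eqref{G3}, and by Lemma~\ref{L1}(a) when $\{i,j\}=\{3,4\}$,
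\begin{equation}\label{B}
\|B_{ji}(\tau)\|\ls\la,\qquad\|B_{ji}(\tau)\|_\op\ls\la\quad\text{if }\{i,j\}\ne\{3,4\}.
\end{equation}
For $\tau\ge1$ we also have $\|B_{ji}(\tau)\|_\op\ls\la\int v(s+\tau)^2u(s)^2ds\ls v(\tau)^{3/2}$, because $\la\ls k$. The commutator of $B_{ji}(\tau)$ with a particle annihilator is linear in the creation operators, and has norm $\ls\la\int v^4u\ls\la$. Thus
\begin{equation}\label{R}
\|R_{ji}(\tau)\|_\op\ls v(\tau)^{3/2},\qquad\|R_{ji}(\tau)\|_+\ls\zeta\qquad(\tau\ge1).
\end{equation}

(a) The first bound follows from \eqref{pair}, \eqref{A} and Lemma~\ref{L1}(c), since $\|a_j(\tau)\|_+\ls n(1+u_j(\tau))$. For the second, integrate from $1$ to $\la^{-3}$ and use \eqref{R} at the upper endpoint.

(b) We drop the indices of $R$ and write
\[
\alpha R(1)=\int_0^\infty\big[\alpha(\tau)\dot R(1+\tau)+\dot\alpha(\tau)R(1+\tau)\big]d\tau .
\]
By (a), the first term is $O(\xi uv^2)$, which is integrable. The second equals
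\[
R\dot A_\alpha-\dot T_\alpha R+[\dot A_\alpha,R].
\]
The first two of these are $O(\xi uv^{3/2})$, by \eqref{R}, \eqref{A} and Lemma~\ref{L1}(c). In the commutator, the terms linear in the creation operators cancel, and
\[
[\dot A_\alpha,R]=\{a_j,\dot T_\alpha\}a_i-\{a_i,\dot T_\alpha\}a_j ,
\]
with $a_i$ and $a_j$ at time $1+\tau$. Here $\{a_i,\dot T_\alpha\}$ vanishes if $i=l$. Otherwise it equals $\pm\la\int ds\int dz\,\phi_s(z)\,a_{\{i,l\}^c}(z,s)^*$, where \eqref{G1} and \eqref{G2} give
\[
\|\phi_s\|_1\ls\frac{\1_{s+\tau\le2}}{\bar s+\tau}+v(s+\tau)^4 .
\]
If $\{i,l\}=\{3,4\}$, then also $\|\phi_s\|_2\ls v(s+\tau)^4$, and we apply Lemma~\ref{L1}(a). In the other cases we use the operator norm. By \eqref{int}, the commutator is $O(\la n\,uv^{3/2})$. Since $\int uv^{3/2}<\infty$, the proof is complete.
\end{proof}

\subsection{Lemma Four}

Finally, we need some regularity of $Y$. It comes from the Pauli principle, in the form
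\begin{equation}\label{pauli}
a_4^*(x)h(z,s)=\big(a_4^*(x)-a_4^*(z,s)\big)h(z,s),\qquad\|a_4^*(x)h(z,s)\|_\op\ls|x-z|+s ,
\end{equation}
and similarly for $a_3^*$. We write
\begin{equation}\label{Y0}
Y=Y_0+a_4^*A_1-a_3^*A_2,\qquad Y_0=\eta-a_4^*T_1+a_3^*T_2 .
\end{equation}
The field $Y_0$ contains only creation operators, and $\|Y_0\|_\op\ls\la$.

\begin{lem}\label{L4}
We have $\|Y\|_{(s)}\ls\zeta\bar s^{-1/4}+k^{-1/2}q$ for $s\le1$, and $\|Y(y)-Y(0)\|\ls\zeta|y|$.
\end{lem}

\begin{proof}
The contribution of $\eta$ to $\|Y\|_{(s)}$ is $O(\la)$. By symmetry, it remains to bound $a_4^*(0)\alpha'\alpha$, with $\alpha'=a_j(y,s)$, $j\le2$, and $\alpha=a_1(0)$. Integrate \eqref{pair} over $[0,1]$. The boundary term at $\tau=1$ is $O(\zeta)$. By the second bound in \eqref{A} and Lemma~\ref{L1}(c),
\[
\alpha'\alpha=-\{\alpha',T_\alpha\}+O(\zeta+k^{-1/2}q).
\]
The anticommutator vanishes for $j=1$. For $j=2$, its parts containing $G''$ have operator norm $O(\la)$. By \eqref{pauli} and \eqref{heat}, the remaining part, multiplied by $a_4^*(0)$, has operator norm
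\[
\ls\la\int_0^2ds'\,(\bar s+s')^{-3/2}\int K_{s'}(z)(|z|+s')\,dz\ls\la\bar s^{-1/4}.
\]
This proves the first claim.

For the second we use \eqref{Y0}. Call $\sup_y\|F(y)-F(0)\|/|y|$ the Lipschitz constant of $F$. A hole field is Lipschitz in operator norm, with constant at most $C$ times its norm. So $\eta$ has Lipschitz constant $O(\la)$. The constant of $a_4^*A_1$ is $\ls\|(1+\om_1)^{1/2}A_1\|\ls\zeta$, by \eqref{Tb}.

In $T_1$, the part with $G_1''$ has constant $\ls\la\int uv^2$, since $(1+|p|)$ times the multiplier of $G_1''$ is bounded. The remaining part of $a_4^*T_1$ is a superposition, with weights $O(\la K_s(z))$ and $s\le2$, of the fields $a_2^*(x-z,s)\,a_4^*(x)h(x-z,s)$. By \eqref{pauli}, each has constant $\ls s^{-1/2}u(s)(|z|+s)$. The integral of these constants is $O(\la)$. The other spin is treated in the same way.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s4}

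\subsection{Lower Bound}

Let $X=\la(h+Y)$ and $r=b-X/\tilde g$. The lower bound $\min\cE\ge\cE_*-C\la^4$ is immediate from the following two-sided estimate.

\begin{prop}\label{P}
In every state,
\[
\big|\cE-\cE_*-q^2-\tilde g\|r\|^2\big|\le\tfrac12q^2+C\la^4,\qquad\|r\|\ls(k^{-1/2}+\ell)\,\xi .
\]
\end{prop}

\begin{proof}
\emph{Completing the squares.} The definition of $S$ gives $\sum_i(a_i,\om_iT_i)=\la(D,h)$. Hence
\begin{equation}\label{sq1}
\sum_i\|\om_i^{1/2}a_i\|^2=\sum_i\|\om_i^{1/2}A_i\|^2-2\la\re(h,D)-W .
\end{equation}
Define
\[
Z=\int_0^1\big(a_2\dot A_1-a_1\dot A_2\big)(\tau)\,d\tau,\qquad R=R_{21}(0)-Z .
\]
By \eqref{pair} and Lemma~\ref{L1}(c), $R=R_{21}(1)+O(\la n)$. Since $1-\la\Gamma=\la/\tilde g$,
\[
b=(\la/\tilde g)h+Y+Z+R,\qquad r=\la\Gamma Y+Z+R .
\]
Now $\tilde g\|b\|^2=\tilde g\|r\|^2+2\re(X,b)-\|X\|^2/\tilde g$. Insert $b=D+m+h$ in $(h,b)$, and the last formula for $b$ in $(Y,b)$. This gives
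\begin{equation}\label{sq2}
\tilde g\|b\|^2=\tilde g\|r\|^2+(\la+\la^2\Gamma)\big(\|h\|^2+\|Y\|^2\big)+2\la\re(h,D+m)+2\la\re(Y,Z+R).
\end{equation}
Moreover $(Y,Z)=\sum_i(\cT_i[Y],\om_iA_i)$, so that
\[
\sum_i\|\om_i^{1/2}A_i\|^2+2\la\re(Y,Z)=q^2-W',\qquad W'=\la^2\sum_i\|\om_i^{1/2}\cT_i[Y]\|^2 .
\]
Together with \eqref{en}, \eqref{sq1} and \eqref{sq2}, this yields the identity
\begin{align}
\cE={}&\cE_0+q^2+\tilde g\|r\|^2+\big(\la^2\Gamma\|h\|^2-W\big)+\big(\la^2\Gamma\|Y\|^2-W'\big)\nonumber\\
&+\la\big(\|h\|^2+\|Y\|^2\big)+2\la\re\big[(Y,R)+(h,m)\big]-2\eps n^2 .\label{id}
\end{align}

\emph{The two differences.} By Lemma~\ref{L2}(a), the first difference in \eqref{id} equals $\la^2\cE_2+O(\la^2n^2)$. By Lemmas~\ref{L2}(b) and~\ref{L4}, the second is $O(\la^2\zeta^2+\la q^2)$.

\emph{The cross terms.} Lemmas~\ref{L3}(b) and~\ref{L1}(d) give
\[
|(Y,R_{21}(1))|\le n\|a_4R_{21}(1)\|+n\|a_3R_{21}(1)\|+\|\eta^*R_{21}(1)\|\ls\zeta\xi .
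\]
Hence $(Y,R)=O(\zeta\xi)$. Next, $\langle a_3a_1\rangle=0$ implies
\[
(h,a_4^*a_1)=(a_4,a_3a_4a_1)=(a_4,a_3R_{41}(0))+(a_4,B_{41}a_3)+(a_4,[a_3,B_{41}]).
\]
The first term is $O(n\xi)$ by Lemma~\ref{L3}, and the second is $O(\la n^2)$ by \eqref{B}. The third vanishes, because $[a_3,B_{41}]$ is linear in $a_2^*$. By symmetry, $(h,m)=O(\zeta\xi)$.

\emph{The third-order term.} Normal ordering and Lemma~\ref{L1}(d) give $(\eta,m)=O(\la n^2)$, where the contractions again vanish by conservation of momentum. They also give $\|\eta\|^2=\|\eta\|_0^2+O(\la^2n^2)$. In $\|h\|^2+\|m\|^2$ the quadratic terms cancel, since $\|a_1\|=\|a_3\|$ and $\|a_2\|=\|a_4\|$. What is left is
\begin{equation}\label{hm}
\|h\|^2+\|m\|^2=\nu_\up\nu_\dn+\|a_4a_3\|^2-\|a_4a_1\|^2-\|a_3a_2\|^2+2\re(a_3a_1,a_4a_2).
\end{equation}
Each pair in \eqref{hm} contains a hole. By Lemma~\ref{L3}(a) it has the form $B+R(1)+O(\xi)$, with the appropriate indices. For any two of these pairs, \eqref{G3} and Lemma~\ref{L3}(b) give
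\[
|(B,R'(1))|\le\|B^*R'(1)\|\ls\la\xi\int v^2u\ls\la\xi .
\]
By \eqref{wick}, for $|J|=|J'|=2$ with $J$ and $J'$ equal or disjoint, $\langle a_J(x,s)a_{J'}(y,s')^*\rangle$ differs from its value in $\Omega$ by $O(n^2u(s)u(s'))$. Hence $(B,B')=(B,B')_0+O(\la^2n^2)$. Also $(B_{31},B_{42})_0=0$. In view of \eqref{E3}, we conclude that
\[
\|h\|^2+\|Y\|^2=\nu_\up\nu_\dn+\la^2\cE_3+O(\zeta\xi+\ell^2\xi^2).
\]

The total error in \eqref{id} is therefore $O(\la\zeta\xi+\la\ell^2\xi^2)$. By \eqref{n} this is $O(\la\xi^{3/2}+\la\ell^2\xi^2)$. For small $\la$, Young's inequality bounds it by $\frac12q^2+C\la^4$.

\emph{The bound on $r$.} Insert $A_i=A_i'-\la\cT_i[Y]$ in $Z$. The part with $A_i'$ is $\ls q\int_0^1u(\tau)\bar\tau^{-1/2}d\tau\ls k^{-1/2}q$. By Lemmas~\ref{L2}(c) and~\ref{L4}, the other part equals
\[
-\la\int_0^1K_\tau^2*Y\,d\tau+O(\la k^{-1/2}\zeta)=-\la\Gamma Y+O(\la k^{-1/2}\zeta).
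\]
Since $\|R\|\ls\ell\xi$, the claim follows.
\end{proof}

\subsection{Upper Bound for Bounded Coupling}

Let
\[
\Psi=e^{S+S'}\Omega,\qquad S'=-\la\int_0^1d\tau\int dy\,D(y,\tau)^*\,Y_0(y).
\]
Both $S$ and $S'$ are translation invariant and preserve $N_\up$ and $N_\dn$. So $\Psi$, once normalized, defines a state. We claim that in this state
\begin{equation}\label{trial}
q\ls\la^2 .
\end{equation}
Since $\tilde g=\la(1+g\gamma)$, Proposition~\ref{P} then gives
\begin{equation}\label{ub}
\min\cE\le\cE_*+C(1+g)\la^4 .
\end{equation}

The exponent is an even polynomial in the creation operators. Thus $a_i\Psi=[a_i,S+S']\Psi$, that is,
\[
A_i\Psi=-\la\big(\cT_i[Y_0]+V_i\big)\Psi,\qquad V_i(x)=\int_0^1d\tau\int dy\,D(y,\tau)^*[a_i(x),Y_0(y)].
\]
It suffices to show that
\begin{equation}\label{V}
\|(1+\om_i)^{1/2}V_i\|\ls\la .
\end{equation}
Indeed, \eqref{V} and \eqref{Tb} imply $\|A_i\|\ls\la^2$, and hence $\|Y-Y_0\|\ls\la^2$ by \eqref{Y0}. Since $A_i'\Psi=\la(\cT_i[Y-Y_0]-V_i)\Psi$ and $\la k^{-1/2}\ls1$, a second use of \eqref{Tb} gives \eqref{trial}.

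To prove \eqref{V}, let $C$ be a field as in Lemma~\ref{L1}(a). That lemma, with $\phi$ a heat kernel, and \eqref{mult} show that
\begin{equation}\label{obs}
\big\|f\big(a_1^*(\cdot+z,\tau)\,C\big)\big\|\ls u(s)\|C\|_\op\qquad\text{if }|f|\ls e^{-sE_k},\quad0<s\le1 .
\end{equation}
For bounded multipliers on $M_3$ or $M_4$ we may take $s=1$. We estimate the integrand of $V_i$ at fixed $\tau$, and obtain $O(\la u(\tau))$ in each case.

For the part $\eta$ of $Y_0$, use Lemma~\ref{L1}(d) and \eqref{obs}. By symmetry between the spins, it remains to treat
\[
a_4^*(y)T_1(y)=\la\int_0^\infty ds\int dz\,G_1(y-z,s)\,a_4^*(y)\,a_2^*(z,s)\,h(z,s),
\]
which does not contain $a_1^*$. If $a_i$ is contracted with $a_4^*(y)$, apply \eqref{obs} with $C=a_2^*(\tau)T_1$. Otherwise $a_i$ is contracted with a factor at $z$, which produces the multiplier $(1+\om_i)^{1/2}e^{-s\om_i}$. We split $G_1=G_1'+G_1''$.

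\emph{The part $G_1''$.} By Lemma~\ref{L1}(b), $\int G_1''(y-z,s)D(y,\tau)^*a_4^*(y)\,dy=O(v(s)u(\tau))$. The supremum of the multiplier, times the operator norms of the two remaining factors at $z$, is $O(u(s)v(s))$. The $s$-integral converges.

\emph{The part $G_1'$.} Fix $w=y-z$ and $s\le2$, and apply \eqref{obs}. If $i\ge3$, then $\|C\|_\op\ls u(\tau)u(s)$, which is integrable in $s$. If $i=2$, the multiplier is $\ls s^{-1/2}e^{-sE_k/2}$, and $\|C\|_\op\ls u(\tau)(|w|+s)$ by \eqref{pauli}. Integration against $K_s(w)$ leaves $O(u(\tau)u(s))$ once more.

This proves \eqref{V}, and hence \eqref{ub}.

\subsection{Upper Bound for Large Coupling}

We now remove the factor $1+g$ from \eqref{ub}. Let $g\ge1$, so that $\la$ and $k$ are comparable and $\xi\gtrsim k^2$. Put $\psi(x,y)=c_\dn(y)c_\up(x)$, and let $\cK_0$ be the sum of the kinetic energies in $x$ and $y$. We first show that, in every state and at arbitrary points,
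\begin{equation}\label{loc}
\|\cK_0\psi(x,y)+\delta(x-y)X(x)\|\ls k^{-5/2}\xi,\qquad\|c_\sigma(x)c_{\sigma'}(y)c_{\sigma''}(z)\|\ls k^{-2}\xi .
\end{equation}

For $i\le2$, the bound $\|h(s)-h\|_\op\ls s$ and \eqref{mult} give $\|\om_i(T_i-\la\cT_i[h])\|\ls\la$. Together with Lemma~\ref{L4}, this shows that for $\tau\le1$
\[
\dot a_i(\tau)=-\dot\cT_i[X](\tau)+O(\xi/k),\qquad\|X\|_{(\tau)}\ls\xi/k,\qquad\|\dot a_i(\tau)\|\ls u(\tau)\xi/k .
\]
Consider a product of two or three particle annihilators, all at time $\tau$. At $\tau=1$ it is $O(1)$. Its derivative is $O(u^2\xi/k)$; for three factors we use the last statement of Lemma~\ref{L2}(c). Since $\int_0^1u^2\ls1/k$, the product at $\tau=0$ is $O(k^{-2}\xi)$. The hole operators are bounded and can be moved to the left, so the second bound in \eqref{loc} follows. The same estimates give
\[
\cK_0\psi(x,y)=a_2(y)\dot a_1(x,0)-a_1(x)\dot a_2(y,0)+O(k^{-5/2}\xi),
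\]
and Lemma~\ref{L2}(c) at $\tau=0$ yields the first bound.

For the rest of this subsection we return to the original lattice units. The fields $\psi$, $b$ and $r$ are multiplied by $k^3$, while $X$ and $\cK_0$ are multiplied by $k^2$, so that $r=b-X/g$. With $\Xi=k^{5/2}\xi$, Proposition~\ref{P} and \eqref{loc} say that
\begin{equation}\label{lat}
\|r\|,\quad\|\cK_0\psi(x,y)+\delta_{x,y}X(x)\|,\quad\|c_\sigma(x)c_{\sigma'}(y)c_{\sigma''}(z)\|\ \ls\ \Xi .
\end{equation}
Let $\cP$ denote restriction to the diagonal $x=y$, and define
\[
\cW=\cP(1+\cK_0/g),\qquad\tilde b=\cW\psi,\qquad H_\theta=H-(g-\theta)\sum_x\tilde b(x)^*\tilde b(x)\qquad(1\le\theta\le g).
\]
Then $H_g=H$. Also, $H_\theta-\theta\sum b^*b$ is a sum of even terms of finite range, with coefficients bounded uniformly in $g$ and $\theta$. By \eqref{lat}, $\|\tilde b-r\|\ls\Xi/g$ and $\|\tilde b\|\ls\Xi$.

It follows that $g\|r\|^2\ge g\|\tilde b\|^2-C\Xi\|\tilde b\|$. So Proposition~\ref{P} gives
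\[
L^{-3}\langle H_\theta\rangle\ge k^5(\cE_*-C\la^4)+\tfrac14\Xi^2+\theta\|\tilde b\|^2-C\Xi\|\tilde b\| .
\]
Hence there are universal constants $\theta_0$ and $C_0$ such that, for $\theta_0\le\theta\le g$,
\begin{equation}\label{Phi}
\Phi(\theta):=L^{-3}\inf{\rm spec}\,H_\theta-k^5(\cE_*-C_0\la^4)\ \ge\ \tfrac18\Xi^2 .
\end{equation}
Here $\Xi$ is evaluated in the normalized projection onto the ground states of $H_\theta$. By \eqref{ub} we may assume $g>\theta_0$. Since $g\|r\|^2-g\|\tilde b\|^2=O(\Xi^2)$ in every state, the trial state \eqref{trial} gives
\begin{equation}\label{Phi0}
\Phi(\theta_0)\ls k^5\la^4 .
\end{equation}

We claim that, in the ground state of $H_\theta$,
\begin{equation}\label{bt}
\|\tilde b\|\ls\Xi/\theta .
\end{equation}
First, adding a particle raises the ground state energy of $H_\theta$ by at most a constant. To see this, apply $O_x=c_\up^*(x)\big(1-c_\dn^*(x)c_\dn(x)\big)$ to a ground state and average over $x$. The operator $O_x$ commutes with $\sum b^*b$, so $\|[H_\theta,O_x]\|_\op\ls1$. Moreover $\sum_xO_x^*O_x$ counts the empty sites, of which there are at least $L^3/2$. The same argument applies to the other spin. As $\tilde b$ removes two particles, the variational principle gives
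\begin{equation}\label{gs}
(\tilde b,[\tilde b,H_\theta])\le C\|\tilde b\|^2 .
\end{equation}

Next we normal order the commutator. On a pair of opposite spins, $H_\theta$ acts as
\[
\cK_\theta=\cK_0+g\cP^*\cP-(g-\theta)\cW^*\cW=(1-\cP^*\cP)\cK_0+(\theta\cW^*-\cK_0\cP^*)\cW .
\]
The quadratic part of $[\tilde b,H_\theta]$ is $\cW\cK_\theta\psi$. Since $\cW\cW^*=1+O(1/g)$, with finite range, \eqref{lat} shows that this part equals $\theta\tilde b+O(\Xi)$. The quartic part consists of boundedly many terms $c^*ccc$. Their coefficients are bounded, because $[b(x),\sum b^*b]=b(x)$ has no quartic part and $\theta/g\le1$. By \eqref{lat}, this part is $O(\Xi)$ as well. So \eqref{gs} gives $\theta\|\tilde b\|^2\ls\Xi\|\tilde b\|$, which is \eqref{bt}.

The function $\Phi$ is concave. By the variational principle, \eqref{bt} and \eqref{Phi}, its right derivative satisfies
\[
\Phi'(\theta)\le\|\tilde b\|^2\le C\theta^{-2}\Phi(\theta).
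\]
As $\theta^{-2}$ is integrable, $\Phi(g)\ls\Phi(\theta_0)$. With \eqref{Phi0}, this proves $\min\cE\le\cE_*+C\la^4$ uniformly in $g$.

\subsection{Passing to the Limit}\label{limits}

We have shown that $|\min\cE-\cE_*|\le C\la^4$ for large $L$, uniformly in $g<\infty$. Letting $g\to\infty$ at fixed $L$ extends this to $g=\infty$.

At fixed $\eps>0$, the quantities $\cE_2$ and $\cE_3$ are Riemann sums of bounded functions that are continuous almost everywhere. They therefore converge as $L\to\infty$. We then let $\eps\to0$. The functions $\Pi_{ij}$ increase in this limit, and by \eqref{B} and Lemma~\ref{L1}(d) each term in \eqref{E3} stays $O(\la^2)$. Monotone convergence gives $\cE_2\to k^{-7}e_2$ and $\cE_3\to k^{-8}e_3$, and also the bounds stated after \eqref{e3}. Multiplying by $k^5$ proves Theorem~\ref{thm1}. \qed

\section{Proofs of Theorem \ref{thm2} and Corollary \ref{cor1}}\label{s5}

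\begin{proof}[Proof of Theorem \ref{thm2}]
The energy is at least $e_0$ and increases with $g$. So we may assume that $\la$ is small, $g<\infty$ and $0<\rho_\dn\le\rho_\up$. If $\rho_\dn\ge\la\rho$, the claim follows from Theorem~\ref{thm1} and the bounds on $e_2$ and $e_3$. Assume therefore that $\nu:=\nu_\dn<\la$.

Let $a_j^>=\1_{\om_j\ge1}a_j$ and $d=c_\dn-a_2^>$, and put $F=d\,a_3^*$. Then
\[
b=D+F+a_4^*a_1+a_2^>a_3^*,\qquad\|d\|_\op\ls1,\qquad\|d\|^2=\nu-\|a_2^>\|^2 .
\]
In this proof we redefine
\[
q^2=\sum_i\big\|\om_i^{1/2}(a_i+\la\cT_i[F])\big\|^2,\qquad\xi=q+\la\nu^{1/2}.
\]
By \eqref{Tb}, $\|a_j^>\|\ls\xi$ and $\|\dot a_i(\tau)\|\ls\xi u_i(\tau)$. Splitting $a_j$ at $\om_j=1$ gives $\|F\|_+\ls\nu^{1/2}+\xi$.

We use $\tilde g\|b\|^2\ge2\la\re(F,b)-\la^2\|F\|^2/\tilde g$ and $(F,D-D(1))=\sum_i(\cT_i[F],\om_ia_i)$. By \eqref{en} and Lemma~\ref{L2}(b),
\[
\cE-\cE_0\ge q^2+\la\|F\|^2-2\la\big|(F,D(1)+a_4^*a_1+a_2^>a_3^*)\big|-C\la^2(\nu+\xi^2)-C\eps .
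\]
Integrating time derivatives as before, we find
\[
\|a_3D(1)\|\ls\xi\int v^3\ls\xi,\qquad\|a_3a_1\|\ls\xi\log\tau_0+\tau_0^{-1}\quad(\tau_0\ge2).
\]
Take $\tau_0=1/(\la\nu^{1/2})\le\nu^{-3/2}$. Since $\|a_4\|_\op=\nu^{1/2}$ and $\nu^{1/2}\log(1/\nu)\ls1$, the scalar product above is $O(\nu^{1/2}\xi)$.

Finally, $\|F\|^2=\nu_\up\|d\|^2-\|a_3d\|^2$. Splitting $a_3$ at $\om_3=\theta$, in the manner of Rumin \cite{Ru}, gives $\|a_3d\|^2\ls\theta\nu+q^2/\theta$. Choose $\theta$ to be a large multiple of $\la$. All errors involving $q$ are then absorbed by $q^2$, and
\[
\cE\ge\cE_0+\la\nu_\up\nu-C\la^2\nu-C\eps .
\]
Let $L\to\infty$ and then $\eps\to0$. Since $\rho_\up\ge\rho/2$, this is the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
We work in rescaled units with $L=\infty$ and $\eps=0$. Since $a\ls1$, we may assume that $k$ is small. It suffices to show that
\begin{equation}\label{cont}
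\cE_2=\cE_2^{\rm cont}-k\,\frac{12\beta+\gamma}{40}(6\pi^2)^{2/3}\nu_\up\nu_\dn\big(\nu_\up^{2/3}+\nu_\dn^{2/3}\big)+O(k^2),\qquad\cE_3=\cE_3^{\rm cont}+O(k).
\end{equation}

We have $|E_k(p)-p^2|\ls k^2|p|^4$. So the Fermi energies differ from their continuum values by $O(k^2)$, and the Fermi seas differ by sets of measure $O(k^2)$. Consequently the multiplier of $G_i(s)$ differs from its continuum version by $O(k^2)$ in $L^1$, and by $O(k)$ in $L^2$. This holds uniformly for $s\ge1$, and for all $s$ on any fixed ball. For $s\ge1$, momenta $|p|>1/k$ contribute exponentially little, so the periodicity of momentum space plays no role.

In \eqref{E2} we replace one factor at a time. The region $s\ge1$ then changes by $O(k^2)\int v^4$. For $s\le1$, the terms containing $G_1''$ or $G_2''$ involve only bounded momenta, and change by $O(k^2)$. The remaining term, combined with $\Gamma\nu_\up\nu_\dn$, is the integral over $M_3\times M_4$ of $\int_1^\infty\|K_s\|_2^2ds-J$. Here, with $P=p_3+p_4$ and $z=E_k(p_3)+E_k(p_4)$,
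\[
J=\int_0^1ds\int dp\,e^{-2sE_k(p)}\big(e^{sy(p)}-1\big),\qquad y(p)=z-\frac4{k^2}\sum_j\Big(1-\cos\frac{kP^j}2\Big)\cos kp^j .
\]
We now use $\|K_s\|_2^2=(8\pi s)^{-3/2}+O(k^2s^{-5/2})$ and $y=z-P^2/2+O(k^2(1+p^2))$. They show that $\int_1^\infty\|K_s\|_2^2ds$, and the part of $J$ containing $e^{sy}-1-sy$, differ from their continuum values by $O(k^2)$. In the part linear in $y$, cubic symmetry allows us to replace $\cos kp^j$ by $1-k^2E_k(p)/6$. Moreover,
\[
\int_0^1s\big(\|K_s\|_2^2-(8\pi s)^{-3/2}\big)ds=k\beta+O(k^2),\qquad\int_0^1s\,ds\int E_ke^{-2sE_k}dp=\frac\Gamma2+O(1).
\]
Therefore
\[
J-J^{\rm cont}=k\beta\big(z-P^2/2\big)+k\gamma P^2/24+O(k^2).
\]
Up to $O(k^2)$, both $z$ and $P^2$ have the mean $\frac35(6\pi^2)^{2/3}(\nu_\up^{2/3}+\nu_\dn^{2/3})$ over $M_3\times M_4$. This proves the first part of \eqref{cont}.

For $\cE_3$, consider first the last three terms of \eqref{e3}, in the region where a particle momentum $p$ exceeds a large constant. There the product of the two reciprocal denominators is $O(|p|^{-4})$ and changes by $O(k^2|p|^{-2})$, while three further momenta range over bounded sets. This region thus changes by $O(k)$, including the continuum momenta outside the Brillouin zone. In the complementary region, and for the part $s\ge1$ of $\Pi_{12}$, we use the time integral defining $B_{ji}$ and replace one factor at a time. The $L^2$ bound on the multipliers shows that these kernels change by $O(k)\int v^3$ in $L^2$. The rest of $\Gamma-\Pi_{12}$ is bounded and, by the computation above, changes by $O(k)$ pointwise. This proves the second part of \eqref{cont}.
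\end{proof}

\end{document}
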